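\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ninv}{\mathrm{ninv}}
\DeclareMathOperator{\ord}{ord}
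\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}

\title{The ascending chain condition for log canonical thresholds in foliated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Let $X$ be a normal complex variety and $\F$ a foliation on $X$, of any rank and not necessarily algebraically integrable. We prove McKernan's conjecture: in fixed dimension, the largest $t$ for which $(1-t)K_X+tK_\F$ is log canonical belongs to a set satisfying the ascending chain condition. We also prove the ascending chain condition for log canonical thresholds of foliated pairs, and of adjoint foliated structures, in every dimension and rank.

\tableofcontents

\section{Introduction}
An \textit{adjoint foliated structure} is a quintuple $(X,\F,B,C,t)$, where: $X$ is a normal quasi-projective variety of dimension $n$ over $\CC$; $\F$ is a foliation on $X$; $B$ and $C$ are effective $\RR$-divisors with $C\geq B^{\ninv}$; and $t\in[0,1]$ is a number such that
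\[
K_t:=(1-t)(K_X+B)+t(K_\F+C)
\]
is $\RR$-Cartier. Here $B^{\ninv}$ is the part of $B$ whose components are not $\F$-invariant. The choices $C=B$, $C=B^{\ninv}$ and $B=0$ give the conventions found in the literature.

Our goal is to show that the thresholds at which these structures stop being log canonical cannot accumulate from below. We first fix the terminology.
\begin{itemize}
\item \textbf{Foliations} (see \cite{CS}): A \textit{foliation} of rank $r$ is a saturated subsheaf $\F\subset T_X$ of rank $r$ that is closed under the Lie bracket. Its canonical class is $K_\F=-c_1(\F)$. It induces a foliation $\F_Y$ on every birational model $Y$. For a prime divisor $E\subset Y$ we put $\epsilon(E)=0$ if $E$ is invariant, and $\epsilon(E)=1$ if it is not.
\item \textbf{Singularities} (see \cite{CHL}): Let $\pi:Y\to X$ be birational. The \textit{log discrepancy} of a prime divisor $E\subset Y$ is
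\[
A_t(E)=\mult_E\big((1-t)K_Y+tK_{\F_Y}-\pi^*K_t\big)+(1-t)+t\,\epsilon(E).
\]
The structure is \textit{log canonical} (lc) if $A_t(E)\geq0$ for all $E$. For $t=0$ this says that the pair $(X,B)$ is lc, and for $t=1$ that the foliated pair $(\F,C)$ is lc.
\item \textbf{Chain conditions:} A set of real numbers satisfies the ACC (resp.\ DCC) if it contains no infinite strictly increasing (resp.\ decreasing) sequence.
\end{itemize}
For $t=0$, the ACC for log canonical thresholds is a theorem of Hacon, McKernan and Xu \cite{HMX}. There are two foliated versions of the problem.
\begin{itemize}
\item One can vary $t$. In 2022 McKernan conjectured that the resulting \textit{interpolated} thresholds satisfy the ACC; see \cite[Conjecture A.2]{CHL} and the variants that follow it. For surfaces, $1$ is known to be isolated among these thresholds \cite{SS,XuS}. Cascini, Liu, Spicer and Svaldi proved the conjecture for algebraically integrable foliations \cite{CLSS}.
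\item One can vary the boundary. For $t=1$ the ACC was proved by Y.-A.~Chen when $n\leq3$ (see \cite{Ch}, and also \cite{Li}), and by Das, Liu and Mascharak for algebraically integrable foliations \cite{DLM}.
\end{itemize}
These works rely on a resolution theorem and a minimal model program for the foliations they consider. We use neither, and we solve both problems for all foliations.

\begin{theorem}\label{th:main}
Fix $n$ and a DCC set $\Gamma\subset[0,\infty)$. Let $X$ range over normal quasi-projective varieties of dimension $n$, let $\F$ range over foliations on $X$, and let $B,C,B',C'$ range over divisors with coefficients in $\Gamma$ such that $C\geq B^{\ninv}$ and $C'\geq (B')^{\ninv}$. Each of the following sets satisfies the ACC:
\begin{itemize}
\item[i)] The set of numbers
\[
\sup\{t\in[0,1]\;;\;(X,\F,B,C,t)\text{ is lc}\},
\]
where $K_X+B$ and $K_\F+C$ are $\RR$-Cartier and the structure is lc for some $t$.
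\item[ii)] The set of numbers
\[
\sup\{s\geq0\;;\;(X,\F,B+sB',C+sC',t)\text{ is lc}\},
\]
where $t\in\Gamma\cap[0,1]$, the structure $(X,\F,B,C,t)$ is lc, and $(1-t)B'+tC'$ is non-zero and $\RR$-Cartier.
\end{itemize}
\end{theorem}

\begin{remark}
We deduce this from the gap statement of Theorem \ref{th:gap}. On the way we show that every lc structure has a crepant model on a $\QQ$-factorial klt variety (Proposition \ref{prop:mod}), and that on such a variety the interpolated threshold is computed by a divisor (Theorem \ref{th:kollar}).
\end{remark}

The method comes from Belotto's resolution of ideals in the presence of a foliation by curves \cite{Be}. There an ideal is closed under repeated differentiation along the foliation, which gives its \textit{tangency chain}. An algorithm that ignores the foliation is applied to the result, and its centres turn out to be compatible with the foliation.

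In higher rank $\F$ need not be locally free, and its vector fields do not detect $K_\F$. We therefore replace the iterated derivatives by the chain of \textit{Wronskians} along $\F$. The ideals $\fa_m$ of a valuation $v$ are stable under this chain, up to a shift given by the foliated log discrepancy of $v$. The construction that ignores the foliation is the choice of a Koll\'ar component computing $\lct(\fa_m)$. Proposition \ref{prop:compare} shows that, asymptotically, this component is at least as singular for $\F$ as $v$ is.

Other ingredients are also borrowed. The approximation of a valuation by Koll\'ar components and the use of bounded complements follow Li and Xu \cite{LX,Xu}, with the uniform estimate of Ein, Lazarsfeld and Smith \cite{ELS}. The reduction of an ACC statement to the boundedness of Fano varieties follows McKernan and Prokhorov \cite{MP}. Our log discrepancy function is a form of Temkin's K\"ahler seminorm \cite{Te}. Xu and Zhuang \cite{XZ} study log discrepancies of differential forms, and their specialization along Koll\'ar components, for a different purpose.

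\subsection{Example}
The classical proof proceeds by adjunction to a divisor of log discrepancy zero. This step fails for foliations with transcendental leaves. Let $\F$ be generated on $\CC^2$ by
\[
\partial=x\frac{\partial}{\partial x}+y^k\frac{\partial}{\partial y},\qquad k\geq2,
\]
and let $S=\{x=0\}$. The linear part of $\partial$ is not nilpotent, so $\F$ is lc \cite[Fact I.ii.4]{McP}. Hence $(\CC^2,\F,S,0,t)$ is lc for all $t$, and $A_t(S)=0$. But $\partial|_S$ vanishes to order $k$, so adjunction gives $K_S+tk[0]$, which is not lc for $t>1/k$.

The restriction has lost the term $x\,\partial/\partial x$. This term survives on the normal bundle of $S$, where the induced vector field has no zero outside the zero section. For this reason we do adjunction to the punctured normal bundle. The dimension then stays equal to $n$, and the induction is on the codimension of the centre.

\subsection{Applications and Related Problems}
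\textbf{Application: Thresholds of foliated pairs.} Taking $t=1$ and $B=B'=0$ in part ii) removes the hypothesis $n\leq3$ from the main theorem of \cite{Ch}.

\begin{corollary}
Fix $n$ and a DCC set $\Gamma\subset[0,\infty)$. The thresholds $\lct(\F,C;C')$ satisfy the ACC, where $(\F,C)$ is an lc foliated pair of any rank on a variety of dimension $n$, the divisor $C'\neq0$ is $\RR$-Cartier, and $C,C'$ have coefficients in $\Gamma$.
\end{corollary}

\noindent\textbf{Application: The gap at $1$.} Log canonicity is a closed condition on $t$. Thus part i) gives the $1$-gap conjectured in \cite[Conjecture A.6]{CHL}.

\begin{corollary}
For every $n$ there is $\tau>0$ with the following property. Let $\dim X=n$ and let $K_X$ and $K_\F$ be $\QQ$-Cartier. If $(X,\F,0,0,t)$ is lc for some $t>1-\tau$, then $\F$ is lc.
\end{corollary}

\noindent\textbf{Related Problems.} For surfaces the best constant is $\tau=1/6$, see \cite{XuS}. Our proof gives no explicit value. We also do not treat structures with a nef part in the sense of generalized pairs.

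\section{Foliations and Valuations}
If $r=0$ or $t=0$, Theorem \ref{th:main} reduces to \cite{HMX}. From now on $\F$ has rank $r\geq1$.

\subsection{Log discrepancies}
Let $K=\CC(X)$. We identify $\F$ with its generic stalk, a $K$-subspace of $\Der_\CC(K)$. A \textit{valuation} is a real valuation of $K$ that is trivial on $\CC$. It is \textit{divisorial} if it is a positive multiple of some $\ord_E$. A \textit{frame} of $\F$ is a non-zero element $\xi\in\bigwedge^r\F$. We put $\xi(f_1,\dots,f_r)=\langle\xi,df_1\wedge\dots\wedge df_r\rangle$ and
\[
a_\xi(v)=\sup_{f_1,\dots,f_r\in K^*}\Big(\sum_i v(f_i)-v\big(\xi(f_1,\dots,f_r)\big)\Big).
\]
This function is homogeneous in $v$ and lower semicontinuous for pointwise convergence. It satisfies $a_{h\xi}(v)=a_\xi(v)-v(h)$. We write $a_\xi(E)$ for $a_\xi(\ord_E)$. The letter $\zeta$ always denotes a frame of $\Der_\CC(K)$.

Let $y_1,\dots,y_n$ be \'etale coordinates on a smooth model, and let $v$ be monomial in some of them. The derivations $\delta_i=y_i\,\partial/\partial y_i$ satisfy $v(\delta_if)\geq v(f)$. Write $\xi=\sum_Jh_J\delta_J$, where $\delta_J$ runs over the $r$-fold wedge products. Then $h_J=\xi(y_J)/\prod_{j\in J}y_j$, and therefore
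\begin{equation}\label{eq:mon}
a_\xi(v)=-\min_Jv(h_J).
\end{equation}
For $v=\ord_E$, the derivations in $\F$ that are logarithmic along $E$ form a direct summand of the module of all logarithmic derivations. A basis of this summand is a \textit{logarithmic basis at $E$}. Its wedge product $\xi$ has $a_\xi(E)=0$.

It follows that, on every normal model, minus the divisor of $\xi$ is
\[
K_\F=\sum_P\big(a_\xi(P)-\epsilon(P)\big)P.
\]
In the same way $\zeta$ defines $K_X$. Canonical divisors will always be represented like this. If $X$ is $\QQ$-factorial and $v$ has a centre on $X$, we put
\[
A_\F(v)=a_\xi(v)-v(K_\F),\qquad A_X(v)=a_\zeta(v)-v(K_X).
\]
These do not depend on the frames, and on divisors they are the usual log discrepancies.

\begin{lemma}\label{lem:approx}
Let $v$ be a valuation with $a_\zeta(v)<\infty$ and with a centre on a given model of $K$. Then $a_\xi(v)<\infty$. Given a finite set $\Sigma\subset K^*$ and $e>0$, there is a divisorial or trivial valuation $v'$, whose centre specializes to that of $v$, such that
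\[
|v'-v|<e\text{ on }\Sigma,\qquad a_\zeta(v')<a_\zeta(v)+e,\qquad a_\xi(v')<a_\xi(v)+e.
\]
\end{lemma}
\begin{proof}
For a transcendence basis $x=(x_1,\dots,x_n)$ and a valuation $u$, put
\[
d(u)=a_\zeta(u)-\sum u(x_i)+u(\zeta(x))\geq0.
\]
Choose $x$ so that $d(v)$ is as small as we wish. Let $\delta_i=x_i\,\partial/\partial x_i$ and $\xi=\sum h_J\delta_J$. Testing $a_\zeta(u)$ on the tuple obtained from $x$ by replacing $x_i$ with $f$ gives $u(\delta_if)\geq u(f)-d(u)$. Hence
\begin{equation}\label{eq:sandwich}
-\min u(h_J)\leq a_\xi(u)\leq-\min u(h_J)+r\,d(u).
\end{equation}
In particular $a_\xi(v)$ is finite.

Add the $x_i$, the non-zero $h_J$ and $\zeta(x)$ to $\Sigma$. Take a resolution of the given model on which the divisors of $\zeta$ and of the elements of $\Sigma$ are supported on one simple normal crossings (snc) divisor. Let $y_1,\dots,y_n$ be coordinates at the centre of $v$ such that $y_1,\dots,y_k$ define the components through that centre. Let $v''$ be the monomial valuation with weights $v(y_1),\dots,v(y_k)$. It agrees with $v$ on $\Sigma$ and on $\zeta(y)$. By \eqref{eq:mon},
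\[
a_\zeta(v'')=\sum_{i\leq k}v(y_i)-v(\zeta(y))\leq a_\zeta(v).
\]
So $d(v'')\leq d(v)$. We obtain $v'$ by perturbing the weights to rational numbers, and \eqref{eq:sandwich} gives the bound on $a_\xi(v')$.
\end{proof}

\begin{lemma}\label{lem:AFAX}
If $X$ is $\QQ$-factorial and klt, then $A_\F(v)\leq A_X(v)$ for every divisorial valuation $v$ with a centre on $X$.
\end{lemma}
\begin{proof}
The question is local. By \eqref{eq:mon}, both sides are unchanged if we extend $v$ to a finite cover that is \'etale in codimension one. So we may assume that $X$ is klt and $K_\F=K_X=0$. The $(n-r)$-form $\omega$ whose contraction with $\zeta$ is $\xi$ is then a reflexive form. By \cite[Theorem 1.4]{GKKP}, reflexive forms on a klt variety are regular on every resolution. Write $\zeta=h\,\delta_1\wedge\dots\wedge\delta_n$ in coordinates adapted to $v$. The coefficients of $\omega$ in the basis formed from the $dy_i/y_i$ are $\pm h_J/h$. Thus $v(h_J)\geq v(h)$, and \eqref{eq:mon} gives the result.
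\end{proof}

\subsection{The Wronskian chain}
For $k\geq1$ put $N_k=\binom{k+r}{r}$ and $M_k=kN_k/(r+1)=\binom{k+r}{r+1}$. Given a frame $\xi=\partial_1\wedge\dots\wedge\partial_r$, define
\[
W_k(f_1,\dots,f_{N_k})=\det\big(\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}f_j\big)_{|\alpha|\leq k,\;1\leq j\leq N_k}.
\]
In particular $W_1(1,f_1,\dots,f_r)=\xi(f_1,\dots,f_r)$.

\begin{lemma}\label{lem:W}
The Wronskians have the following properties.
\begin{itemize}
\item[i)] $W_k$ depends only on $\xi$, and replacing $\xi$ by $h\xi$ multiplies it by $h^{M_k}$.
\item[ii)] $W_k(gf_1,\dots,gf_{N_k})=g^{N_k}W_k(f_1,\dots,f_{N_k})$.
\item[iii)] If $W_1(f_0,\dots,f_r)\neq0$, the value of $W_k$ on the $N_k$ monomials of degree $k$ in $f_0,\dots,f_r$ is a non-zero constant times $W_1(f_0,\dots,f_r)^{M_k}$.
\item[iv)] If $a_\zeta(v)<\infty$, then $v\big(W_k(f_1,\dots,f_{N_k})\big)\geq\sum v(f_j)-M_k\,a_\xi(v)$.
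\end{itemize}
\end{lemma}
\begin{proof}
Since $\F$ is closed under brackets, a change of basis with matrix $U$ acts on the operators $\partial^\alpha$ by a block triangular matrix. Its diagonal blocks are $\mathrm{Sym}^jU$ for $j\leq k$, so its determinant is $(\det U)^{M_k}$. This proves i). The Leibniz rule gives ii).

For iii), use ii) and the equality $kN_k=(r+1)M_k$ to reduce to $f_0=1$. By i) we may assume that $\partial_if_j$ is the identity matrix. Then $(\partial^\alpha f^\beta)$ is triangular, with diagonal entries $\alpha!$.

For divisorial $v$, part iv) follows from i) by using a logarithmic basis. The general case follows from Lemma \ref{lem:approx}.
\end{proof}

\subsection{Results from birational geometry}
Let $V\to Z$ be projective and surjective. A divisor is \textit{pseudo-effective} (resp.\ \textit{big}) \textit{over} $Z$ if its restriction to the generic fibre is.

\begin{theorem}[Campana--P\u aun]\label{th:CP}
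Let $V$ be smooth and let $\Delta$ be an snc $\RR$-divisor with coefficients in $[0,1]$. If $K_V+\Delta$ is pseudo-effective over $Z$, then so is $K_\G+\Delta^{\ninv}$, for every foliation $\G$ on $V$.
\end{theorem}
\begin{remark}
When $Z$ is a point and $\Delta$ is rational, this is \cite[Theorem 1.3]{CP}: the quotient of the orbifold cotangent bundle defined by $\G$ has determinant $K_\G+\Delta^{\ninv}$. In general, compactify without changing the generic fibre. Add to $\Delta$ a small multiple of a general ample divisor, and a general sufficiently ample divisor pulled back from the base. Then $K_V+\Delta$ is big, and we may increase $\Delta$ slightly to make it rational. Apply the absolute case, restrict to the generic fibre and pass to the limit.
\end{remark}

Let $X$ be $\QQ$-factorial and klt, and let $\eta\in X$ be a point of codimension at least $2$, not necessarily closed. A \textit{Koll\'ar component} over $\eta$ is a prime divisor $S$ with centre $\eta$ that is the exceptional locus of a projective birational morphism from a $\QQ$-factorial variety $Y$ onto a neighbourhood of $\eta$, where $(Y,S)$ is plt and $-S$ is relatively ample. We also use the following results.
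\begin{itemize}
\item[(R1)] \cite[Corollaries 1.3.2 and 1.4.3]{BCHM}. A klt pair $(V,\Delta)$ has a small $\QQ$-factorialization. Suppose that $V$ is $\QQ$-factorial. Every exceptional divisor $E$ of log discrepancy at most $1$ is the exceptional locus of a projective birational morphism $V_1\to V$, with $V_1$ $\QQ$-factorial and $-E$ relatively ample. If $\Delta$ is big over $Z$ and $K_V+\Delta\equiv_Z0$, then every $\RR$-divisor on $V$ has a terminating minimal model program (MMP) over $Z$.
\item[(R2)] \cite[Theorem 2.3]{Fu}. Let $Y\to X$ be projective and birational, with $(Y,B_Y)$ $\QQ$-factorial and dlt. After finitely many steps of an MMP over $X$ with scaling of an ample divisor, $K_Y+B_Y$ is a limit of classes movable over $X$.
\item[(R3)] \cite[Proposition 2.10]{LX}; see \cite[\S2]{Ki} for non-closed points. The log canonical threshold of an $\fm_\eta$-primary ideal is computed by a Koll\'ar component over $\eta$.
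\item[(R4)] \cite[Theorem 1.8]{Bi1}, applied to $(Y,S)$. There is an integer $q=q(X,\eta)$ such that every Koll\'ar component over $\eta$ is an lc place of a pair $(X,\frac1q\dv g)$ that is lc at $\eta$, with $g\in\fm_\eta$.
\item[(R5)] \cite[Theorem 0.1]{Ta}. If $\mathfrak j$ is the Jacobian ideal of $X$, multiplier ideals satisfy $\mathfrak j\cdot\J(f^{\lambda+\lambda'})\subset\J(f^\lambda)\J(f^{\lambda'})$.
\item[(R6)] \cite[Corollary 1.3]{BMSZ}. Let $(F,\Delta)$ be a projective lc pair with $K_F+\Delta\equiv0$. If $\Delta\geq\sum b_iD_i$, where $b_i\geq0$ and the $D_i$ are non-zero, effective, integral and numerically proportional, then $\sum b_i\leq\dim F+1$.
\item[(R7)] \cite[Theorem 1.1]{Bi2}. For $e>0$, the $e$-lc Fano varieties of a fixed dimension form a bounded family.
\end{itemize}

\section{Graded Foliations}
\subsection{Seifert bundles}\label{ssec:seifert}
Let $V$ be a normal variety of dimension $n-1$ and $L$ a $\QQ$-Cartier $\QQ$-divisor on $V$. The associated \textit{Seifert bundle} (see \cite[\S9.3]{Ko}) is
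\[
p:\V=\Spec_V\bigoplus_{j\in\mathbb Z}\OO_V(\lfloor jL\rfloor)z^j\longrightarrow V.
\]
Its function field is $\wt K=\CC(V)(z)$. An element $fz^j$ with $f\in\CC(V)$ is \textit{homogeneous} of degree $j$. For a prime divisor $P\subset V$, let $m_P$ be the denominator of $\mult_PL$ and let $\wt P$ be the reduced preimage of $P$. Then $p^*P=m_P\wt P$ and $\dv z=p^*L$. We put $B_L=\sum(1-1/m_P)P$. The divisors $\wt P$ generate the class group, so $\V$ is $\QQ$-factorial if $V$ is.

For a valuation $u$ of $\wt K$, let $\bar u$ be its restriction to $\CC(V)$. If $u$ is divisorial, $\bar u$ is divisorial or trivial. When $\bar u$ has a centre on $V$, put $\beta(u)=u(z)-\bar u(L)$. If $\sigma$ is homogeneous of degree $j$ and $\dv\sigma=p^*G$, then
\begin{equation}\label{eq:beta}
u(\sigma)=\bar u(G)+j\,\beta(u).
\end{equation}
We call $u$ \textit{graded} if $u(\sum f_jz^j)=\min u(f_jz^j)$. Every valuation agrees on homogeneous elements with a unique graded one.

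A foliation $\wt\F$ on $\V$ is \textit{graded} if it is spanned by derivations of degree $0$. We always use frames $\wt\xi$ and $\wt\zeta$ of degree $0$. If $u$ is graded, multilinearity and the Leibniz rule show that $a_{\wt\xi}(u)$ may be computed on homogeneous elements. It therefore depends only on $\bar u$, and we denote it by $a_{\wt\xi}(\bar u)$. For an arbitrary valuation $u$ we get
\begin{equation}\label{eq:graded}
a_{\wt\xi}(u)\geq a_{\wt\xi}(\bar u),\qquad a_{\wt\zeta}(u)\geq a_{\wt\zeta}(\bar u).
\end{equation}
Write $\wt\zeta=z\partial_z\wedge\zeta_V$, with $\zeta_V$ a frame of $\Der_\CC\CC(V)$. By \eqref{eq:mon}, $a_{\wt\zeta}(Q)=a_{\zeta_V}(Q)$ for every divisor $Q$ over $V$. Hence $K_\V=p^*(K_V+B_L)$, and $\V$ is klt if $(V,B_L)$ is.

The derivations of degree $0$ in $\wt\F$ restrict to a foliation $\G$ on $V$, possibly of rank $0$. The kernel of this restriction is either zero or spanned by $z\partial_z$. Accordingly, $\G$ has the frame $\xi_V=\wt\xi(\,\cdot\,)$ or $\xi_V=z^{-1}\wt\xi(z,\,\cdot\,)$. For all divisors $Q$ over $V$ and all prime divisors $P\subset V$ we have
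\begin{equation}\label{eq:G}
a_{\xi_V}(Q)\leq a_{\wt\xi}(Q),\qquad\epsilon(\wt P)\leq\epsilon(P).
\end{equation}
The first inequality is clear from the definition. For the second, let $P$ be $\G$-invariant. At a general point it has an analytic equation that is a first integral of $\G$. An $m_P$-th root of its pull-back is an equation of $\wt P$ and a first integral of $\wt\F$.

\begin{lemma}\label{lem:psef}
Let $V\to Z$ be projective and surjective. Let $(V,\Delta)$ be lc, with $\Delta\geq B_L$ and $K_V+\Delta$ pseudo-effective over $Z$. Put $\wt\Delta=p^*(\Delta-B_L)$. On every log resolution $\psi:V'\to V$ there is a divisor $\Psi$, pseudo-effective over $Z$, such that
\[
\mult_Q\Psi\leq a_{\wt\xi}(Q)\ \text{ for all prime }Q\subset V',\qquad p^*\psi_*\Psi\leq K_{\wt\F}+\wt\Delta^{\ninv}.
\]
\end{lemma}
\begin{proof}
Let $\Delta'$ be the positive part of the crepant boundary on $V'$. By Theorem \ref{th:CP}, $\Psi=K_{\G_{V'}}+(\Delta')^{\ninv}$ is pseudo-effective over $Z$. We have
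\[
\mult_Q\Psi=a_{\xi_V}(Q)-\epsilon(Q)(1-\mult_Q\Delta').
\]
For $P\subset V$ we also have $m_P(1-\mult_P\Delta)=1-\mult_{\wt P}\wt\Delta$ and $m_P\,a_{\wt\xi}(P)=a_{\wt\xi}(\wt P)$. Both inequalities now follow from \eqref{eq:G}.
\end{proof}

\subsection{The initial foliation}\label{ssec:initial}
Let $Y$ be a $\QQ$-factorial model of $K$ and $S\subset Y$ a prime divisor with $(Y,S)$ plt. Let $w=\ord_S$ and fix $y\in K$ with $w(y)=1$. Put $L=(\dv y-S)|_S$ and let $p:\V\to S$ be the Seifert bundle. For a function $f$ and an $\RR$-divisor $D$ on $Y$, define
\[
\ini f=(f/y^{w(f)})|_S\,z^{w(f)},\qquad\ini D=p^*\big((D-(\mult_SD)S)|_S\big).
\]
Then $\ini(\dv f)=\dv(\ini f)$.

A derivation $\partial$ that is logarithmic along $S$ induces a derivation $\wt\partial$ of degree $0$ of $\mathrm{gr}_wK=\CC(S)[z^{\pm1}]$. A logarithmic basis $\partial_1,\dots,\partial_r$ of $\F$ at $S$ induces a basis of a graded foliation $\wt\F$ of rank $r$, the \textit{initial foliation}. In this situation we always take $\xi=\bigwedge\partial_i$ and $\wt\xi=\bigwedge\wt\partial_i$, and similarly for $\zeta$ and $\wt\zeta$. Thus $a_\xi(w)=a_\zeta(w)=0$. Comparing the two determinants column by column gives
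\begin{equation}\label{eq:inW}
\ini W_k(f_1,\dots,f_{N_k})=\wt W_k(\ini f_1,\dots,\ini f_{N_k})
\end{equation}
whenever the right-hand side is non-zero.

\begin{lemma}\label{lem:initial}
In this situation:
\begin{itemize}
\item[i)] $B_L$ is the different of $(Y,S)$, and $\ini K_Y=K_\V$. If $D$ is a prime divisor, $\ini D$ is effective and integral.
\item[ii)] The divisor $\Theta_\F:=\ini K_{\F_Y}-K_{\wt\F}$ is effective and integral. If $D$ is an invariant prime divisor, every non-invariant component of $\ini D$ is a component of $\Theta_\F$.
\item[iii)] Let $Q$ be a divisor over $S$. There are a graded valuation $u$ with $\bar u=\ord_Q$, and divisorial valuations $w_e$ for $e\in\QQ_{>0}$ with the same centre on $Y$ as $Q$, such that for each $f\in K^*$ and all small $e$,
\[
w_e(f)=w(f)+e\,u(\ini f),\quad a_\xi(w_e)=e\,a_{\wt\xi}(Q),\quad a_\zeta(w_e)=e\,a_{\wt\zeta}(Q).
\]
\end{itemize}
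\end{lemma}
\begin{proof}
At a general point of a prime divisor $P\subset S$, the pair $(Y,S)$ is analytically the quotient of $(\CC^n,\{x_1=0\})$ by a cyclic group of some order $m$. The group acts on $x_1$ and $x_2$ by faithful characters and fixes the other coordinates, and the different has coefficient $1-1/m$ (see \cite[3.35]{Ko}).

Write $y=x_1y'$. Since $y$ is invariant under the group, the order of $y'|_{x_1=0}$ along $x_2=0$ is prime to $m$. Hence $m_P=m$. Locally $\V$ is the quotient, by a free action, of the normal bundle of $\{x_1=0\}$ minus its zero section, and $\ini f$ is the term of lowest order in $x_1$. A prime divisor $D\neq S$ has a holomorphic equation $g_D$ on the cover, and $\ini D$ is the divisor of $g_D|_{x_1=0}$.

On the cover write $\xi=g\xi_0$, where $\xi_0$ generates the determinant of $\F\cap T(-\log\{x_1=0\})$. Then $-\dv g$ is the pull-back of $K_{\F_Y}+\epsilon(S)S$, and $\wt\xi=g|_{x_1=0}\,\wt\xi_0$. Here $\wt\xi_0$ is obtained by setting $x_1=0$ in the coefficients of $\xi_0$ with respect to $x_1\partial_{x_1},\partial_{x_2},\dots,\partial_{x_n}$. So $\Theta_\F$ is the divisor of zeros of the holomorphic field $\wt\xi_0$. For the foliation $T_Y$ this field has no zeros, which completes the proof of i).

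If $D$ is invariant, the contraction of $\xi_0$ with $dg_D/g_D$ is a holomorphic logarithmic field. If also $\wt P\subset\ini D$, it follows that $x_2$ divides the contraction of $\wt\xi_0$ with $dx_2$. Thus either $\wt P$ is invariant or $\wt\xi_0$ vanishes on it. This proves ii).

For iii), start from a log resolution of $(Y,S)$ and repeatedly blow up the centre of $Q$. We reach a model with coordinates $y_1,\dots,y_n$ at the generic point of $Q$ in which $S=\{y_1=0\}$ and $Q=\{y_1=y_2=0\}$. Let $w_e$ be monomial with weights $(1,e)$, and choose $u$ with $u(\ini y_1)=0$. The first formula is then clear. If $\xi=\sum h_J\delta_J$, then $\wt\xi=\sum h_J|_S\,\wt\delta_J$, so the other two follow from \eqref{eq:mon}.
\end{proof}

\subsection{Crepant modifications}
\begin{proposition}\label{prop:mod}
Let $(X,\F,B,C,t)$ be lc, with $B=0$ if $t=1$. There is a projective birational morphism $\pi:Y\to X$, with reduced exceptional divisor $E$, such that for $B_Y=\pi_*^{-1}B+E$ and $C_Y=\pi_*^{-1}C+E^{\ninv}$:
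\begin{itemize}
\item[i)] $Y$ is $\QQ$-factorial and $(Y,B_Y)$ is dlt, so $Y$ is klt;
\item[ii)] $(1-t)(K_Y+B_Y)+t(K_{\F_Y}+C_Y)=\pi^*K_t$;
\item[iii)] if $0<t<1$ and $K_X+B$ is $\RR$-Cartier, then $K_Y+B_Y=\pi^*(K_X+B)$, so $(X,B)$ is lc.
\end{itemize}
\end{proposition}
\begin{proof}
For a prime divisor $P\subset X$ we have $0\leq A_t(P)\leq(1-t+t\epsilon(P))(1-\mult_PB)$. So the coefficients of $B$ are at most $1$. Applying (R2) to a log resolution, we obtain $Y$ satisfying i), with $K_Y+B_Y$ a limit of classes movable over $X$.

Say that a divisor on $Y$ has property $(*)$ if, for each component $S$ of $E$, it has non-negative degree on general complete intersection curves in the general fibres of $S\to\pi(S)$. The divisor $(K_Y+B_Y)|_S=K_S+\Delta$ is pseudo-effective over $\pi(S)$, so $K_Y+B_Y$ has $(*)$. The pair $(Y,S)$ is plt and $(S,\Delta)$ is lc. Thus $\wt\Delta=\ini B_Y$ has coefficients at most $1$. By Lemma \ref{lem:initial} ii),
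\[
p^*\big((K_{\F_Y}+C_Y)|_S\big)\geq K_{\wt\F}+\Theta_\F+\ini(B_Y^{\ninv})\geq K_{\wt\F}+\wt\Delta^{\ninv}.
\]
By Lemma \ref{lem:psef}, $K_{\F_Y}+C_Y$ has $(*)$ as well.

We claim that an exceptional divisor $N$ with $(*)$ satisfies $N\leq0$. Suppose that its positive part $N^+$ is non-zero. Then $N^+$ satisfies $(*)$ on its own components. Let $d=\dim\pi(N^+)$, and cut $Y$ by $d$ general hyperplane sections of $X$ and $n-2-d$ general hyperplane sections of $Y$. On the resulting surface, $N^+$ restricts to a non-zero exceptional divisor with non-negative self-intersection. This is impossible.

Apply the claim to the difference of the two sides of ii), which is $\sum_SA_t(S)S\geq0$. This proves ii). In case iii), $K_\F+C$ is also $\RR$-Cartier. By the claim, both $K_Y+B_Y-\pi^*(K_X+B)$ and $K_{\F_Y}+C_Y-\pi^*(K_\F+C)$ are $\leq0$. By ii), both vanish.
\end{proof}

\section{Computation of the threshold by a Koll\'ar component}
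\subsection{Statement of the result}
In this section $X$ is $\QQ$-factorial and klt, and $\Theta$ is an effective $\RR$-divisor. For a point $x\in X$ of positive codimension, not necessarily closed, put
\[
\rho(v)=\frac{v(\Theta)-A_\F(v)}{A_X(v)},\qquad\mu_x=\mu_x(X,\F,\Theta)=\sup_v\rho(v),
\]
where $v$ runs over the divisorial valuations that are non-negative on $\OO_{X,x}$. This number is finite. Indeed, choose $f_i\in\OO_{X,x}$ with $\xi(f_1,\dots,f_r)\neq0$. The numerator is then at most the value of $v$ on the fixed divisor $\Theta+K_\F+\dv\xi(f_1,\dots,f_r)$, and $X$ is klt.

\begin{theorem}\label{th:kollar}
If $\mu_x>0$, then $\mu_x=\rho(\ord_S)$, where $S$ is either a prime divisor on $X$ through $x$, or a Koll\'ar component over a point $\eta$ that specializes to $x$. In particular, $\mu_x$ is rational if $\Theta$ is a $\QQ$-divisor.
\end{theorem}

\subsection{Proof of Theorem \ref{th:kollar}}
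We first find a real valuation that computes $\mu_x$, and then replace it by Koll\'ar components. This needs two propositions, whose proofs occupy the next two subsections. In both, $\eta$ has codimension at least $2$ and $(R,\fm)$ is the local ring $\OO_{X,\eta}$.

\begin{proposition}\label{prop:compare}
Let $\Delta$ be an effective $\QQ$-divisor with $(X,\Delta)$ lc at $\eta$. Let $S$ be a Koll\'ar component over $\eta$ that is an lc place of $(X,\Delta)$, and let $w=\ord_S$. Let $v$ be a valuation centred at $\eta$ such that $A_X(v)<\infty$ and $v\leq\tau w$ on $R$, for some $\tau>0$. Then
\[
v(\Delta)-A_\F(v)\leq\tau\big(w(\Delta)-A_\F(w)\big).
\]
\end{proposition}

\begin{proposition}\label{prop:finite}
Fix $M\geq1$. For $g\in\fm$, the function $\rho$ attains a maximum on the divisorial valuations that compute the log canonical threshold of $\fq_g=(g)+\fm^M$. As $g$ varies, this maximum takes finitely many values.
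\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:kollar}]
\textit{Step 1: a limit valuation.} Choose divisorial valuations $v_j$ with $A_X(v_j)=1$ and $\rho(v_j)\to\mu_x$. For $0\neq f\in\OO_{X,x}$ we have $0\leq v_j(f)\leq1/\lct_x(f)$. By Tychonoff's theorem the sequence has a cluster point $v$, which is a valuation. By lower semicontinuity,
\begin{equation}\label{eq:limit}
A_X(v)\leq1,\qquad v(\Theta)-A_\F(v)\geq\mu_x.
\end{equation}
Since $\mu_x>0$, the valuation $v$ is not trivial. Let $\eta$ be its centre. If $\eta$ has codimension one we are done, so assume that it has codimension at least $2$.

\textit{Step 2: approximation.} Let $\fa_m=\{f\in R\,;\,v(f)\geq m\}$ and $c_m=\lct(\fa_m)$. By Lemma \ref{lem:approx}, the usual inequalities for divisorial valuations extend to $v$. They give
\[
c_m\leq1/m,\qquad v(\J(f^\lambda))\geq\lambda v(f)-1.
\]
By (R3), there is a Koll\'ar component computing $c_m$. Let $w$ be its valuation, and let $\varphi=\inf w(f)/v(f)$, the infimum being over $0\neq f\in\fm$.

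Given such an $f$, choose a rational $\lambda$ with $m+1\leq\lambda v(f)\leq m+2$. Then $\J(f^\lambda)\subset\fa_m$. When $k\lambda$ is an integer, (R5) gives $\mathfrak j^{k-1}f^{k\lambda}\subset\fa_m^k$. Therefore $w(\fa_m)\leq\lambda w(f)+w(\mathfrak j)$. There is a constant $\kappa$, depending only on $(X,\eta)$, with $w(\mathfrak j)\leq\kappa A_X(w)=\kappa c_mw(\fa_m)$. So
\[
(1-\kappa/m)\,w(\fa_m)\leq(m+2)\,\varphi.
\]
For large $m$ we get $\varphi>0$. The valuation $w_m=w/\varphi$ satisfies $w_m\geq v$ on $R$, and $w_m(\fa_m)=m(1+e_m)$ with $0\leq e_m\to0$.

Let $\Delta=c_m\dv g$, with $g\in\fa_m$ general. Since $c_m<1$, the pair $(X,\Delta)$ is lc at $\eta$ and has $w$ as an lc place. We have $v(\Delta)\geq mc_m$ and
\[
A_X(w_m)=w_m(\Delta)=mc_m(1+e_m)\leq1+e_m.
\]
Proposition \ref{prop:compare}, with $\tau=1/\varphi$, gives $A_\F(w_m)\leq A_\F(v)+e_m$. Also $w_m(\Theta)\geq v(\Theta)$. By \eqref{eq:limit}, for large $m$,
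\begin{equation}\label{eq:near}
\rho(w_m)\geq\frac{\mu_x-e_m}{1+e_m}.
\end{equation}

\textit{Step 3: the supremum is attained.} Let $q$ and $g_m$ be given by (R4) for $w_m$. Choose $M$ with $Mv(\fm)\geq2q$. For large $m$ we have $w_m(\fm^M)\geq2q\geq qA_X(w_m)=w_m(g_m)$. Since $\lct(\fq_{g_m})\geq1/q$, the valuation $w_m$ computes $\lct(\fq_{g_m})$. The corresponding maxima in Proposition \ref{prop:finite} lie between $\rho(w_m)$ and $\mu_x$, and they form a finite set. By \eqref{eq:near}, one of them equals $\mu_x$.

\textit{Step 4: it is attained by a Koll\'ar component.} By Step 3, we may choose $v$ in \eqref{eq:limit} to be divisorial and to compute the threshold of an $\fm$-primary ideal. By (R1), the algebra of its valuation ideals is finitely generated. So there are arbitrarily large $m$ with $\fa_{jm}=\fa_m^j$ for all $j$. For such $m$, taking high powers of $f$ gives $w(f)\geq v(f)\,w(\fa_m)/m$ for all $f\in\fm$. Hence $e_m=0$ in Step 2, and $\rho(w_m)=\mu_x$.
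\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}
We use the notation of \S\ref{ssec:initial} for $S\subset Y$, and we work over $\Spec R$. The divisor $L$ is ample on the projective variety $S_\eta$. The ring $T=\mathrm{gr}_wR$ is finitely generated over the field $T_0=R/\fm$, and its fraction field is $\wt K$. Choose $\ell\geq1$ so divisible that:
\begin{itemize}
\item $\ell L$ is very ample, and $T_j=H^0(S_\eta,jL)z^j$ for all positive multiples $j$ of $\ell$;
\item $\ell K_\F=\dv h$, $\ell K_X=\dv h'$ and $\ell\Delta=\dv g$ on $\Spec R$.
\end{itemize}
For a graded valuation $u$ that is non-negative on $T$, put
\[
\wt A_\F(u)=a_{\wt\xi}(u)-\frac{u(\ini h)}{\ell},\quad
\wt A_X(u)=a_{\wt\zeta}(u)-\frac{u(\ini h')}{\ell},\quad
u(\Delta)=\frac{u(\ini g)}{\ell}.
\]
Let $\mathcal U$ be the set of those $u$ for which $\bar u$ is divisorial or trivial.

The valuation $v$ induces only a filtration on $T$. We first show that this filtration remembers $A_\F(v)$, and then we extract valuations from it. For a homogeneous element $0\neq s\in T$, let
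\[
\nu_0(s)=\sup\{v(f)\,;\,f\in R,\ \ini f=s\},\qquad\nu(s)=\lim_{j\to\infty}\nu_0(s^j)/j,
\]
and let $\nu(0)=\infty$. The limit exists because $\nu_0(ss')\geq\nu_0(s)+\nu_0(s')$. We have $0\leq\nu_0(s)\leq\nu(s)\leq\tau\deg s$. Moreover,
\begin{equation}\label{eq:gauge1}
\nu(ss')\geq\nu(s)+\nu(s'),\quad\nu(s^j)=j\nu(s),\quad\nu(s+s')\geq\min\{\nu(s),\nu(s')\}.
\end{equation}
The last inequality is for elements of equal degree, and follows from the binomial formula.

At each point of codimension one of $X$, the sheaf $\F$ has a basis of regular vector fields. By Lemma \ref{lem:W} i) and normality, $h^{M_k}W_k(f_1,\dots,f_{N_k})^\ell\in R$ whenever all $f_j\in R$. By \eqref{eq:inW}, for homogeneous $s_i\in T$, the bracket
\[
[s_0,\dots,s_r]_\F:=\ini h\cdot\wt W_1(s_0,\dots,s_r)^\ell
\]
is a homogeneous element of $T$. We define $[s_0,\dots,s_n]_X$ in the same way from $\zeta$ and $h'$.

\begin{claim}\label{cl:bracket}
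For homogeneous $s_i\in T$,
\begin{equation}\label{eq:gauge2}
\begin{aligned}
\nu([s_0,\dots,s_r]_\F)&\geq\ell\Big(\sum\nu(s_i)-A_\F(v)\Big),\\
\nu([s_0,\dots,s_n]_X)&\geq\ell\Big(\sum\nu(s_i)-A_X(v)\Big).
\end{aligned}
\end{equation}
\end{claim}
\begin{proof}
The second inequality is the first one for the foliation $T_X$. We may assume that the bracket is non-zero. Fix $e>0$. There is a constant $b$ such that every monomial $s^\alpha$ of degree $k$ in $s_0,\dots,s_r$ has a lift $f_\alpha\in R$ with
\[
v(f_\alpha)\geq\sum\alpha_i\nu(s_i)-ke-b.
\]
Put $F=h^{M_k}W_k((f_\alpha)_\alpha)^\ell\in R$. By \eqref{eq:inW} and Lemma \ref{lem:W} iii), $\ini F$ is a non-zero constant times $[s_0,\dots,s_r]_\F^{M_k}$. For each $i$ we have $\sum_{|\alpha|=k}\alpha_i=M_k$. So Lemma \ref{lem:W} iv) gives
\[
v(F)\geq\ell\Big(M_k\sum\nu(s_i)-N_k(ke+b)-M_kA_\F(v)\Big).
\]
Divide by $M_k$ and use $N_k/M_k=(r+1)/k$. Let $k\to\infty$, and then $e\to0$.
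\end{proof}

\begin{claim}\label{cl:val}
For every homogeneous $0\neq s\in T$ and every $e>0$, there is $u\in\mathcal U$ such that $u(s)\leq\tau\deg s+e$ and
\begin{equation}\label{eq:good}
u(\Delta)-\wt A_\F(u)\geq v(\Delta)-A_\F(v)-e,\qquad\wt A_X(u)\leq A_X(v)+e.
\end{equation}
\end{claim}
\begin{proof}
Choose a homogeneous $0\neq b\in T$ such that $T[1/b]$ is regular and $\ini h'\cdot\wt\zeta^{\otimes\ell}$ has no zero or pole on its spectrum. Put $s_*=s^ib$, with $i$ so large that $\tau\deg b/i<e/2$.

Consider the functions $u$ from the homogeneous elements of $T$ to $[0,\infty]$ that satisfy \eqref{eq:gauge1} and \eqref{eq:gauge2} in place of $\nu$, and such that $u\geq\nu$ and $u(s_*)=\nu(s_*)$. The supremum of a chain of such functions is again one. By Zorn's lemma there is a maximal one, $u$.

We show that $u$ is additive on products, by the smoothing procedure of \cite[\S1.3.2]{BGR}. For homogeneous $\sigma$ with $u(\sigma)<\infty$, put
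\[
u_\sigma(f)=\lim_{j\to\infty}\big(u(\sigma^jf)-j\,u(\sigma)\big).
\]
The sequence is non-decreasing, so $u_\sigma\geq u$. The function $u_\sigma$ satisfies \eqref{eq:gauge1}. It also satisfies \eqref{eq:gauge2}, because Lemma \ref{lem:W} ii) gives
\[
[\sigma^js_0,\dots,\sigma^js_r]_\F=\sigma^{j\ell(r+1)}[s_0,\dots,s_r]_\F,
\]
and similarly for the other bracket. Since $u_{s_*}(s_*)=u(s_*)$, maximality gives $u_{s_*}=u$. Thus $u(s_*f)=u(s_*)+u(f)$ for all $f$. This implies $u_\sigma(s_*)=u(s_*)$ for every $\sigma$ as above, so $u_\sigma=u$. Hence $u(\sigma f)=u(\sigma)+u(f)$. If $u(\sigma)=\infty$, this equality holds by \eqref{eq:gauge1}.

The elements with $u=\infty$ now span a homogeneous prime ideal $\mathfrak p$, and $b\notin\mathfrak p$. Suppose that $\mathfrak p\neq0$. Since $T_{\mathfrak p}$ is regular, there are homogeneous $s_1,\dots,s_n\in T$, with $s_1\in\mathfrak p$, whose differentials form a basis of $\Omega_{T_{\mathfrak p}/\CC}$. Then $[1,s_1,\dots,s_n]_X\notin\mathfrak p$, which contradicts \eqref{eq:gauge2}. So $\mathfrak p=0$, and $u$ defines a graded valuation of $\wt K$.

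Take $s_0=1$ in \eqref{eq:gauge2}. By the Leibniz rule the resulting inequalities extend to quotients, so $\wt A_\F(u)\leq A_\F(v)$ and $\wt A_X(u)\leq A_X(v)$. Moreover, $u(\ini g)\geq v(g)$ and $u(s)\leq\nu(s_*)/i\leq\tau\deg s+e/2$. Finally, approximate $u$ by Lemma \ref{lem:approx} on $\Spec T$. Replace the result by the graded valuation that agrees with it on homogeneous elements. By \eqref{eq:graded}, this does not increase $a_{\wt\xi}$ or $a_{\wt\zeta}$.
\end{proof}

Put $N=w(\Delta)-A_\F(w)$. Since $w(\Delta)=A_X(w)$, Lemma \ref{lem:AFAX} gives $N\geq0$. For $k\geq1$, let $j(k)$ be the smallest multiple of $\ell$ that is at least $kN+1+n\ell$.

\begin{claim}\label{cl:section}
For every finite subset $\mathcal U_0\subset\mathcal U$ there is $0\neq s\in T_{j(k)}$ such that
\[
u(s)\geq k\big(u(\Delta)-\wt A_\F(u)\big)-\wt A_X(u)\qquad\text{for all }u\in\mathcal U_0.
\]
\end{claim}
\begin{proof}
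Let $\Delta_Y$ be the strict transform of $\Delta$. By adjunction, the pair $(S,B_L+\Delta_Y|_S)$ is lc with numerically trivial log canonical class over $\eta$. Take a log resolution $\psi:S'\to S$ that extracts the non-trivial $\bar u$, for $u\in\mathcal U_0$. Let $\Psi$ be given by Lemma \ref{lem:psef}. By Lemma \ref{lem:initial} ii),
\[
p^*\psi_*\Psi\leq\ini(K_{\F_Y}+\Delta_Y)=\tfrac1\ell\dv\ini(gh).
\]
Since $a_\xi(w)=0$, the element $\ini(gh)$ has degree $\ell N$.

The $\QQ$-divisor $k\Psi+\psi^*L$ is big on $S'_\eta$. So there is $f\in\CC(S)^*\otimes\QQ$ with
\[
\dv f+k\Psi+\psi^*L\geq0.
\]
Consider $\sigma=f\cdot\ini(gh)^{k/\ell}\cdot z$. It is a rational power of a homogeneous element, and its degree is $kN+1$. By the last two displays, $\dv\sigma=p^*G$ with $0\leq G\sim_\QQ(kN+1)L$.

Let $u\in\mathcal U_0$. Since $T_\ell$ generates $\OO(\ell L)$ and $u\geq0$ on $T$, formula \eqref{eq:beta} gives $\beta(u)\geq0$. Using $\bar u(\Psi)\leq a_{\wt\xi}(u)$, we obtain
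\[
u(\sigma)\geq k\big(u(\Delta)-\wt A_\F(u)\big)+\beta(u)\geq k\big(u(\Delta)-\wt A_\F(u)\big).
\]
The element $\ini h'$ has degree $-\ell A_X(w)$ and divisor $\ell\,p^*(K_S+B_L)$. So \eqref{eq:beta} also gives
\[
\wt A_X(u)=A_{S,B_L}(\bar u)+A_X(w)\beta(u)\geq A_{S,B_L}(\bar u).
\]

The pair $(S_\eta,B_L)$ is klt and $-(K_S+B_L)$ is ample on $S_\eta$. Let $\J$ be the multiplier ideal of $(S_\eta,B_L+G)$. By Nadel vanishing and Castelnuovo--Mumford regularity with respect to $\ell L$, the sheaf $\OO(j(k)L)\otimes\J$ is globally generated (see \cite[\S9.4]{La}). Let $s$ be a non-zero section. Then
\[
u(s)\geq\bar u(G)-A_{S,B_L}(\bar u)+j(k)\beta(u)\geq u(\sigma)-\wt A_X(u).\qedhere
\]
\end{proof}

We can now finish the proof of the proposition. Fix $k$ and put $e=1/k$. For $u\in\mathcal U$, the set $\{s\in T_{j(k)}\,;\,u(s)>\tau j(k)+e\}$ is a subspace of a finite-dimensional $T_0$-vector space. By Claim \ref{cl:val}, the subspaces for which $u$ satisfies \eqref{eq:good} have zero intersection. So finitely many of them already have zero intersection. Applying Claim \ref{cl:section} to these valuations gives
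\[
\tau j(k)+e\geq k\big(v(\Delta)-A_\F(v)-e\big)-A_X(v)-e.
\]
Divide by $k$ and let $k\to\infty$. Since $j(k)/k\to N$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:finite}}
Let $x_1,\dots,x_d\in R$ lift a transcendence basis of $R/\fm$, and let $k_0=\CC(x_1,\dots,x_d)\subset R$. Then $R$ is the local ring of a closed point on an affine klt variety $X_0$ over $k_0$. Call a subset of $R$ \textit{bounded} if it lies in a finite-dimensional $k_0$-subspace. Since $R/\fm^M$ is finite-dimensional, we may take $g$ in a bounded set.

Consider a bounded number of non-zero ideals, each generated by elements of a fixed bounded set. Such collections are parametrized by a $k_0$-scheme of finite type. Resolve over its generic points, spread out, and use Noetherian induction. This shows that the collections admit log resolutions belonging to finitely many algebraic families. In particular, there are only finitely many possibilities for the log discrepancies of the components, their multiplicities in the ideals, and their intersection pattern.

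Apply this first to the ideals $\fq_g$. Cover each family by finitely many charts, with relative coordinates adapted to the snc divisor. Write each coordinate as a quotient of regular functions on the product of $X_0$ with the parameter space. After a further stratification, the numerators and denominators are non-zero on every fibre.

We obtain an integer $b$ and a bounded set $U$ with the following property. For each $g$ there are non-zero $f_1,\dots,f_b\in U$, including the $x_i$, whose quotients include the coordinates of all charts of a log resolution of $\fq_g$. Together with the $x_i$, the coordinates of a chart are \'etale coordinates over $\CC$. A divisorial valuation $v$ computing $\lct(\fq_g)$ is monomial in one of the charts. By \eqref{eq:mon} and the identity $d\log(f/f')=d\log f-d\log f'$,
\begin{equation}\label{eq:PL}
a_\xi(v)=\max_{|J|=r}\Big(\sum_{j\in J}v(f_j)-v(\xi(f_J))\Big).
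\end{equation}
The differential of an element of $k_0$ is a $k_0$-linear combination of the $dx_i$. By the Leibniz rule, all the $\xi(f_J)$ therefore lie in one finite-dimensional $k_0$-subspace of $K$. After multiplying $\xi$ by a fixed element of $R$, they form a bounded set.

Now take simultaneous log resolutions, again in finitely many families, of $\fq_g$, the $f_j$, the non-zero $\xi(f_J)$ and the fixed divisors $K_\F$ and $\Theta$. The divisorial valuations computing $\lct(\fq_g)$ are the rational rays of the cones spanned by intersecting components that compute it. On each cone, $A_X$ is linear and positive. By \eqref{eq:PL}, $v(\Theta)-A_\F(v)$ is a minimum of linear functions whose differences have integer coefficients. So $\rho$ attains its maximum on a rational ray. Only finitely many cones and linear functions occur as $g$ varies. \qed

\section{The ascending chain condition}
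\subsection{Statement of the result}
Theorem \ref{th:main} will follow from the next statement.

\begin{theorem}\label{th:gap}
Fix $n$, a real number $\mu\geq0$ and a DCC set $I\subset[0,\infty)$. There is $\delta>0$ with the following property. Let $X$ be $\QQ$-factorial and klt of dimension $n$, let $\F$ be a foliation on $X$, and let $\Theta$ have coefficients in $I$. Then, for every point $x\in X$ of positive codimension,
\[
\mu_x(X,\F,\Theta)\notin(\mu,\mu+\delta].
\]
\end{theorem}

\subsection{Proof of Theorem \ref{th:gap}}
We may assume that $I$ contains $0$, $1$ and $\mu$ and is closed under addition, since this enlargement preserves the DCC. Let $(\mathrm H_c)$ be the statement of the theorem for points of codimension at most $c$. When it holds, we denote its constant by $\delta_c$. The induction on $c$ passes through the following global objects.

\begin{definition}\label{def:fib}
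A \textit{$\delta$-fibration} of level $c$ consists of the following data.
\begin{itemize}
\item[a)] A contraction $V\to Z$ of relative dimension between $1$ and $c$, with $V$ $\QQ$-factorial of dimension $n-1$. A $\QQ$-divisor $L$ on $V$, with Seifert bundle $p:\V\to V$. A graded foliation $\wt\F$ on $\V$, and a divisor $\wt\Theta=\sum\theta_P\wt P$ with $\theta_P\in I$.
\item[b)] Effective $\RR$-divisors $\Delta$ and $\Xi$ on $V$ such that $(V,B_L+\Delta)$ is klt, $K_V+B_L+\Delta\equiv_Z0$, $\Xi$ is big over $Z$, and $\Xi\leq\delta\Delta$.
\end{itemize}
Define $D$ by $p^*D=K_{\wt\F}+\mu K_\V+\wt\Theta$. For a divisor $Q$ over $V$, put
\[
A_D(Q)=a_{\wt\xi}(Q)+\mu\,a_{\wt\zeta}(Q)-\ord_QD.
\]
Call $Q$ \textit{horizontal} if its centre dominates $Z$. We require:
\begin{itemize}
\item[c)] $D\equiv_Z\Xi$;
\item[d)] $A_D(Q)\geq0$ for every horizontal $Q$.
\end{itemize}
\end{definition}

The induction hypothesis is used through the following lemma.

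\begin{lemma}\label{lem:upgrade}
Assume $(\mathrm H_c)$ and let $\delta\leq\delta_c$. Given the data \textup{a)} and \textup{b)}, suppose that $A_D(Q)\geq-\delta A_{V,B_L}(Q)$ for every horizontal $Q$. Then \textup{d)} holds.
\end{lemma}
\begin{proof}
The variety $\V$ is $\QQ$-factorial and klt of dimension $n$. Fix a horizontal $Q$, and let $x\in\V$ be the generic point of the preimage of its centre. It has codimension at most $c$. If $u$ is divisorial and non-negative on $\OO_{\V,x}$, then $\bar u$ is trivial or is given by a horizontal divisor. By \eqref{eq:graded},
\[
A_{\wt\F}(u)+(\mu+\delta)A_\V(u)-u(\wt\Theta)\geq A_D(\bar u)+\delta A_{V,B_L}(\bar u)\geq0.
\]
So $\mu_x\leq\mu+\delta$, and $(\mathrm H_c)$ gives $\mu_x\leq\mu$.

Now let $u$ be the graded valuation with $\bar u=\ord_Q$ and $\beta(u)=0$. It is divisorial with centre $x$, and
\begin{equation}\label{eq:AD}
A_D(Q)=A_{\wt\F}(u)+\mu A_\V(u)-u(\wt\Theta),\qquad A_{V,B_L}(Q)=A_\V(u).
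\end{equation}
Hence $A_D(Q)\geq0$.
\end{proof}

The inductive step has two parts.

\begin{proposition}\label{prop:localglobal}
Assume $(\mathrm H_c)$, with $c\geq1$. If $(\mathrm H_{c+1})$ fails, then $\delta$-fibrations of level $c$ exist for every $\delta>0$.
\end{proposition}

\begin{proposition}\label{prop:global}
Assume $(\mathrm H_c)$. If $\delta$ is small enough, there is no $\delta$-fibration of level $c$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:gap}]
If $x$ is the generic point of a prime divisor $P$, then $\mu_x=\mult_P\Theta-\epsilon(P)$. These numbers satisfy the DCC, so $(\mathrm H_1)$ holds. By the two propositions, $(\mathrm H_c)$ implies $(\mathrm H_{c+1})$. The theorem is $(\mathrm H_n)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:localglobal}}
Let $\delta\leq\delta_c$. Choose $(X,\F,\Theta)$ and a point $x$ of codimension at most $c+1$ with $\mu<\mu_x\leq\mu+\delta$. Let $w=\ord_S$ be given by Theorem \ref{th:kollar}. By $(\mathrm H_c)$, $S$ is not a divisor on $X$. So it is a Koll\'ar component $S\subset Y$ over a point $\eta$ of codimension between $2$ and $c+1$.

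Let $Z$ be the closure of $\eta$. We shrink $X$ around $\eta$ freely, so that $S\to Z$ is a contraction. Let $V$ be a small $\QQ$-factorialization of $S$, and identify divisors on $V$ and on $S$. Take $L$ and $\wt\F$ as in \S\ref{ssec:initial}, and put $\wt\Theta=\Theta_\F+\ini\Theta_Y$, where $\Theta_Y$ is the strict transform of $\Theta$. By Lemma \ref{lem:initial}, $\wt\Theta$ has coefficients in $I$, and
\[
p^*\big(D+(\mu_x-\mu)(K_V+B_L)\big)=\ini(K_{\F_Y}+\mu_xK_Y+\Theta_Y).
\]
Write $K_\F+\mu_xK_X+\Theta=\sum d_i\dv h_i$ near $\eta$, with $d_i\in\RR$. The right-hand side above is then $\sum d_i\dv(\ini h_i)$. Its total degree $\sum d_iw(h_i)$ is zero, because $a_\xi(w)=a_\zeta(w)=0$ and $\rho(w)=\mu_x$. Therefore
\[
D\sim_\RR-(\mu_x-\mu)(K_V+B_L).
\]
The pair $(S,B_L)$ is klt and $-(K_S+B_L)$ is ample over $Z$. Choose a general effective $\Delta\sim_\QQ-(K_S+B_L)$ with small coefficients, and put $\Xi=(\mu_x-\mu)\Delta$. This gives a), b) and c).

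Let $Q$ be horizontal, and take $w_e$ as in Lemma \ref{lem:initial} iii). It has centre $\eta$. By \eqref{eq:beta} and the vanishing of the total degree, for small $e$ we have
\[
0\leq A_\F(w_e)+\mu_xA_X(w_e)-w_e(\Theta)=e\big(A_D(Q)+(\mu_x-\mu)A_{V,B_L}(Q)\big).
\]
Lemma \ref{lem:upgrade} gives d). \qed

\subsection{Proof of Proposition \ref{prop:global}}
Suppose that $\delta$-fibrations of level $c$ exist for all $\delta>0$. Let $d$ be the smallest relative dimension that occurs for arbitrarily small $\delta$. We only consider $\delta\leq\min\{1,\delta_c\}$ so small that no smaller relative dimension occurs, and only fibrations of relative dimension $d$.

We will use the following observation twice. Let $V'$ be birational to a $\delta$-fibration $V$ over $Z$. Suppose that $V'$ carries data satisfying a), b) and c), with the same graded foliation, and that $D-\Xi$ and $D'-\Xi'$ have the same pull-back to a common resolution. Then, for horizontal $Q$,
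\begin{equation}\label{eq:crepant}
\begin{aligned}
A_{D'}(Q)&=A_D(Q)+\ord_Q\Xi-\ord_Q\Xi'\\
&\geq-\delta\ord_Q\Delta'\geq-\delta A_{V',B_{L'}}(Q).
\end{aligned}
\end{equation}
By Lemma \ref{lem:upgrade}, $V'$ is a $\delta$-fibration too.

Call a prime divisor $E\subset V$ \textit{marked} if it is horizontal, $A_D(E)=0$ and $\mult_E\Delta\geq1/2$.

\begin{claim}\label{cl:mmp}
If there is a $\delta$-fibration with $k$ marked divisors, then there is one that is a Mori fibre space and has at least $k$ marked divisors. Moreover, $k\leq2(d+1)$.
\end{claim}
\begin{proof}
By (R1), we can run a $(-\Xi)$-MMP over $Z$. At each step we push forward all the divisors. Since $D-\Xi$ and $K_V+B_L+\Delta$ are numerically trivial over $Z$, the observation shows that each step gives a $\delta$-fibration. If a step contracts a horizontal divisor $E$, then $\ord_E\Xi'>\ord_E\Xi$. By \eqref{eq:crepant}, $A_D(E)>A_{D'}(E)\geq0$. So no marked divisor is contracted.

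Since $\Xi$ is big over $Z$, the program ends with a Mori fibre space $V'\to Z'$ on which $\Xi'$ is relatively ample. This is again a $\delta$-fibration. By the choice of $d$, the map $Z'\to Z$ is birational, so marked divisors stay horizontal. The bound on $k$ follows from (R6) on a general fibre.
\end{proof}

Let $k$ be the largest number of marked divisors that occurs for arbitrarily small $\delta$. Fix a small $\delta_0$ such that no $\delta_0$-fibration has more than $k$ marked divisors. Put $e_0=\delta_0/(4+2\mu)$. For $\delta\leq\delta_0$, let $V\to Z$ be a $\delta$-fibration that is a Mori fibre space and has $k$ marked divisors.

\begin{claim}
Every horizontal divisor $E$ over $V$ has $A_V(E)\geq e_0$.
\end{claim}
\begin{proof}
Suppose that $A_V(E)<e_0$. Then $E$ is exceptional, and by (R1) there is an extraction $\pi:V'\to V$ of $E$. Let $L'$ be the strict transform of $L$, so that $m_E=1$. Define $\Delta'$ by $K_{V'}+B_{L'}+\Delta'=\pi^*(K_V+B_L+\Delta)$. Then $\mult_E\Delta'\geq1-e_0\geq1/2$.

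Keep the coefficients of $\wt\Theta$, and give $\wt E$ the coefficient $\epsilon(\wt E)+\mu\in I$. Then $D'=\pi^*D+A_D(E)E$ and $A_{D'}(E)=0$. Put $\Xi'=\pi^*\Xi+A_D(E)E$.

By \eqref{eq:AD} and Lemma \ref{lem:AFAX}, $A_D(E)\leq(1+\mu)A_V(E)$. Also $\ord_E\Xi\leq\ord_E\Delta\leq A_V(E)$. So $\mult_E\Xi'\leq(2+\mu)e_0=\delta_0/2$, and therefore $\Xi'\leq\delta_0\Delta'$. By the observation, applied with $\delta_0$, the variety $V'$ is a $\delta_0$-fibration. It has $k+1$ marked divisors, a contradiction.
\end{proof}

The class $-K_V\equiv_ZB_L+\Delta$ is ample over $Z$. So a general fibre $F$ is an $e_0$-lc Fano variety of dimension $d$. By (R7) there are a constant $b$, independent of $\delta$, and a very ample divisor $H$ on $F$ with $H^d\leq b$ and $-K_F\cdot H^{d-1}\leq b$. Let $\gamma\subset F$ be the intersection of $d-1$ general members of $|H|$. It avoids the singular loci of $V$ and of the foliation $\G$ of \S\ref{ssec:seifert}. By b) and c),
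\begin{equation}\label{eq:small}
0<D\cdot\gamma=\Xi\cdot\gamma\leq\delta\,\Delta\cdot\gamma\leq\delta b.
\end{equation}

We show that $D\cdot\gamma$ lies in a DCC set independent of $\delta$. By the definition of $D$, we have $D=K_\G+\mu K_V+\sum c_PP$, where
\[
c_P=\Big[a_{\wt\xi}(P)-a_{\xi_V}(P)+\epsilon(P)-\epsilon(\wt P)\Big]
+\Big[\epsilon(\wt P)+\mu-\frac{\epsilon(\wt P)+\mu-\theta_P}{m_P}\Big].
\]
By \eqref{eq:G}, the first bracket is a non-negative integer. If $P$ is horizontal, d) gives $0\leq\theta_P\leq\epsilon(\wt P)+\mu$. So the second bracket lies in a DCC set of non-negative numbers that depends only on $I$ and $\mu$. The numbers $P\cdot\gamma$ are non-negative integers, and they vanish unless $P$ is horizontal. The number $K_V\cdot\gamma$ is an integer in $[-b,0]$.

It remains to bound the integer $K_\G\cdot\gamma$ from below. The sheaf $\Omega_F(2H)$ is globally generated, and $\Omega_V|_\gamma$ is an extension of $\Omega_F|_\gamma$ by a trivial bundle. So $\Omega_V|_\gamma\otimes\OO(2H)$ is nef. The dual of $\G|_\gamma$ is a quotient of $\Omega_V|_\gamma$, hence $K_\G\cdot\gamma\geq-2nb$.

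Thus $D\cdot\gamma$ lies in a fixed DCC set, whose positive elements are bounded away from zero. This contradicts \eqref{eq:small} for small $\delta$. \qed

\subsection{Proof of Theorem \ref{th:main}}
We may assume that $0,1\in\Gamma$. By Theorem \ref{th:gap}, if $X$ is $\QQ$-factorial and klt and $\Theta$ has coefficients in $I$, then
\begin{equation}\label{eq:use}
v(\Theta)\leq A_\F(v)+(\mu+\delta)A_X(v)\ \ \forall v
\quad\Longrightarrow\quad
v(\Theta)\leq A_\F(v)+\mu A_X(v)\ \ \forall v,
\end{equation}
where $v$ runs over the divisorial valuations with a centre on $X$. For $t>0$ and $\mu=(1-t)/t$, the conclusion with $\Theta=C+\mu B$ says exactly that $(X,\F,B,C,t)$ is lc.

In both parts we argue by contradiction with a sequence of structures. We omit the index $i$ from the varieties, foliations and divisors.

\medskip
\noindent\textit{Part i).} Suppose that the thresholds $t_i\in(0,1)$ increase strictly to $t$. The $i$-th structure is lc at $t_i$. Apply Proposition \ref{prop:mod} at $t_i$. The modification is crepant for both $K_X+B$ and $K_\F+C$, so we may assume that $X$ is $\QQ$-factorial and klt.

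The numbers $\mu_i=(1-t_i)/t_i$ decrease to $\mu=(1-t)/t$. The divisor $\Theta=C+\mu B$ has coefficients in a fixed DCC set, and
\[
v(\Theta)\leq v(C+\mu_iB)\leq A_\F(v)+\mu_iA_X(v).
\]
By \eqref{eq:use}, for large $i$ the structure is lc at $t>t_i$. This is a contradiction.

\medskip
\noindent\textit{Part ii).} Suppose that the thresholds $s_i>0$ increase strictly. Passing to a subsequence, we may assume that the parameters $t_i\in\Gamma$ are positive and non-decreasing, with limit $t$. Define $\mu_i$ and $\mu$ as above. If $t_i=1$, we replace $B$ and $B'$ by $0$. The $i$-th structure is lc at $s_i$, so the coefficients of $B+s_iB'$ and of $t_i(C+s_iC')$ are at most $1$. Hence $s_i$ has a finite limit $s$.

Apply Proposition \ref{prop:mod} to $(X,\F,B,C,t_i)$. The exceptional divisors have log discrepancy $0$. Since $s_i>0$, they do not appear in the pull-back of $(1-t_i)B'+t_iC'$. Replacing $B'$ and $C'$ by their strict transforms, we may again assume that $X$ is $\QQ$-factorial and klt. Put
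\[
\Theta=C+sC'+\mu(B+sB'),\qquad\Theta'=C+s_iC'+\mu_i(B+s_iB').
\]
The coefficients of $\Theta$ lie in a fixed DCC set, and $\Theta\leq(s/s_i)\Theta'$. By log canonicity and Lemma \ref{lem:AFAX},
\[
v(\Theta')\leq A_\F(v)+\mu_iA_X(v)\leq(1+\mu_i)A_X(v).
\]
Therefore
\[
v(\Theta)\leq A_\F(v)+\big(\mu_i+(s/s_i-1)(1+\mu_i)\big)A_X(v).
\]
The coefficient of $A_X(v)$ tends to $\mu$. By \eqref{eq:use}, $(X,\F,B+sB',C+sC',t)$ is lc for large $i$. If $t_i=t$ for large $i$, this contradicts $s>s_i$.

Otherwise $t_i<t\leq1$ for all $i$. By Proposition \ref{prop:mod} iii), the pairs $(X,B+s_iB')$ are lc. By the ACC for log canonical thresholds of pairs \cite[Theorem 1.1]{HMX}, $(X,B+sB')$ is lc for large $i$. So the structure with boundaries $B+sB'$ and $C+sC'$ is lc for the parameters $0$ and $t$. Log discrepancies are affine in the parameter, so it is lc for $t_i$ too. This again contradicts $s>s_i$. \qed

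\end{document}
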